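\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\title{Betti numbers of random real varieties of large codimension\\ and the hard edge of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotics of the expected Betti numbers of a random $m$-dimensional linear section of a real projective manifold of bounded geometry, as the dimension of that manifold grows to infinity. The answer is universal: it depends on the manifold only through two scalar curvature invariants. For complete intersections of Kostlan hypersurfaces of a common degree, quadrics included, each Betti number divided by the square root of the total complex Betti number converges in $L^1$ to a positive constant, which does not depend on the degree. Every closed connected stably parallelizable $m$-manifold occurs among the components with positive density. These results come from a common local model, a system of random quadrics whose linear parts are the smallest singular values of a large Gaussian matrix.
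\end{abstract}

\section*{Introduction}

How many components does a random real algebraic curve of genus $g$ have? More generally, let $Z\subset\R P^n$ be the zero set of $k$ independent Kostlan polynomials of degree $d$, so that $Z$ has dimension $m=n-k$. When $m=0$, it has $d^{n/2}$ points on average, by E. Kostlan \cite{Ko} and M. Shub and S. Smale \cite{SS}. Its mean Euler characteristic is known from S. S. Podkorytov \cite{Pod} and P. B\"urgisser \cite{Bu}.

Individual Betti numbers have mostly been studied for fixed $n$ and large $d$. D. Gayet and J.-Y. Welschinger bounded their expectations from above by an explicit multiple of $d^{n/2}$, for hypersurfaces in \cite{GW1} and in every codimension in \cite{GW3}. Lower bounds of the same order are in \cite{LL1,GW2,GW3}, and F. Nazarov and M. Sodin \cite{NS2} obtained an asymptotic law for the number of components of hypersurfaces, see also \cite{Wi}. For a given $m$, however, the constants of \cite{GW3} are far apart: the upper one is of order $n^{m/2}$, while the lower one is doubly exponentially small in $n$. They also require $d$ to be large in terms of $n$. For fixed degree and large $n$, A. Lerario and E. Lundberg \cite{LL2} treated a fixed number of quadrics, and E. Subag \cite{Su} proved that the volume of $Z$ concentrates. To our knowledge, even the order of magnitude of the number of components of a curve cut out by $n-1$ random quadrics was unknown.

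We fix $m$ and let $n$ grow. In this regime we obtain an asymptotic equality for every Betti number. Write $b_i$ for the $i$-th rational Betti number. For a closed connected $m$-manifold $\Sigma$, write $N_\Sigma$ for the number of components diffeomorphic to $\Sigma$.

\begin{Theorem}\label{thm1}
For every $m\ge1$, there are positive constants $c_0,\dots,c_m$ with the following property. Let $d=d(n)\ge2$ be any sequence of degrees, and let $Z\subset \R P^n$ be the zero set of $n-m$ independent Kostlan polynomials of degree $d$. Then
$$\frac{b_i(Z)}{d^{(n-m)/2}\,\big(n(d-1)\big)^{m/2}}\ \longrightarrow\ c_i\qquad\text{in }L^1\text{ as }n\to\infty .$$
The same holds for $N_\Sigma(Z)$, with a limit $c_\Sigma$ which depends only on $\Sigma$ and is positive if and only if $\Sigma$ is stably parallelizable.
\end{Theorem}

The total Betti number $B$ of the complex zero set is equivalent to $d^{n-m}(n(d-1))^m/m!$. So Theorem \ref{thm1} is an exact square root law,
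$$b_i(Z)\sim c_i\sqrt{m!\,B}.$$
In particular, a random curve of genus $g$ and large codimension has about $c_0\sqrt{2g}$ components, whatever the degree of its equations. Also, a given closed connected stably parallelizable $m$-manifold is a component of a random intersection of $n-m$ quadrics with probability tending to one.

The same constants govern far more general ensembles. Let $V\subset\R P^N$ be a closed real analytic submanifold of dimension $n$, for instance the real locus of a smooth projective variety. Let $\Lambda$ be a uniformly distributed linear subspace of codimension $n-m$. Thus $V\cap\Lambda$ is the zero set of $n-m$ independent Gaussian members of the linear system which embeds $V$. Denote by $\II_V$ the second fundamental form of $V$ and set, in an orthonormal basis of $T_xV$,
$$\ka(x)^2=\frac1{n^2}\sum_{a,b}|\II_V(e_a,e_b)|^2,\qquad \nu(x)=\frac1n\Big|\sum_a\II_V(e_a,e_a)\Big| .$$
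We only assume that $V$ is \emph{$A$-bounded}. This is a bound on its Taylor expansions which does not involve $n$ or $N$, see \S\ref{notations}.

\begin{Theorem}\label{thm2}
Let $m\ge1$, and let $\beta$ be one of the invariants $b_0,\dots,b_m$, $N_\Sigma$. There is a continuous function $c_\beta:[0,\infty)^2\to[0,\infty)$, homogeneous of degree $m$, such that for every $A>0$,
$$\E\,\beta(V\cap\Lambda)=\frac{n^{m/2}}{\Vol(\R P^n)}\int_V\Big(c_\beta\big(\ka(x),\nu(x)\big)+o(1)\Big)\,dx$$
as $n\to\infty$, uniformly over all $N$ and all $A$-bounded $V\subset\R P^N$ of dimension $n$. If $\ka>0$, then $c_{b_i}(\ka,\nu)>0$, and $c_{N_\Sigma}(\ka,\nu)>0$ if and only if $\Sigma$ is stably parallelizable.
\end{Theorem}

The constants of Theorem \ref{thm1} are $c_i=c_{b_i}(1,0)$ and $c_\Sigma=c_{N_\Sigma}(1,0)$. For a minimal submanifold, the integrand is simply $c_i\ka^m+o(1)$. This covers the Segre variety $\R P^a\times\R P^b$, where $\ka^2=2ab/(a+b)^2$, and the Grassmannian of $a$-planes in $\R^{a+b}$, where $\ka^2=(a-1)(b-1)/ab$.

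Theorem \ref{thm2} also applies in the setting of \cite{GW1,GW3}. There, $X$ is a real projective manifold, $(L,h)$ is a real Hermitian line bundle of positive curvature, and $\R H^0(X,L^d)$ carries the Gaussian measure of the $L^2$-product defined by $h$ and the K\"ahler volume form. We normalize the volumes $\Vol_h$ and $\Vol_{FS}$ as in \cite{GW1}.

\begin{Corollary}\label{cor1}
For every $m\geq1$ and $\ep>0$, there is $n_0$ such that the following holds for every $(X,L,h)$ with $\dim X=n\ge n_0$ and every large enough $d$. The real zero set $Z$ of $n-m$ independent random sections of $L^d$ satisfies
$$\Big|\frac{\E\,b_i(Z)}{n^{m/2}d^{n/2}}-c_i\frac{\Vol_h(\R X)}{\Vol_{FS}(\R P^n)}\Big|\le\ep\,\frac{\Vol_h(\R X)}{\Vol_{FS}(\R P^n)} .$$
\end{Corollary}

So the upper bound of \cite{GW3} has the right order in $n$. We have no closed formula for the $c_i$. They are related as follows to the numbers $e_\R(i,m-i)$ of \cite{GW1}, the Gaussian integrals of $|\det|$ over symmetric matrices of signature $(i,m-i)$.

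\begin{Corollary}\label{cor2}
We have $0<c_i\le 2^{m/2}e_\R(i,m-i)/m!$. When $m$ is even, $\sum_i(-1)^ic_i=(-1/2)^{m/2}/(m/2)!$.
\end{Corollary}

For example, $c_0\le1/\sqrt\pi$ for curves and $1/2<c_1\le1/\sqrt2$ for surfaces.

Here is the mechanism behind these results. At a typical point of $Z$, the Jacobian of the equations is an almost square Gaussian matrix. Its $j$-th smallest singular value is of order $j/\sqrt n$, and the smallest ones bend $Z$ at the scale $1/\sqrt n$. The corresponding singular vectors are random directions, along which the second derivatives look isotropic and the higher ones are negligible. The difficulty is to discard the other directions, since the implicit function theorem only works at the scale $1/n$. We eliminate them one dyadic block of singular values at a time, from the largest down. Each block of equations is independent of the manifold defined by the previous ones, and this yields estimates which are free of $n$ and $N$.

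To pass from local geometry to Betti numbers, we adapt to unbounded curvature the random nets of G. Elek and L. Bowen \cite{El,Bo,ABBG}, together with a lemma of W. L\"uck \cite{Lu}. The positivity of the constants comes from the barrier method of \cite{NS1,LL1,GW2}, applied after the elimination.

The first section establishes the asymptotic formula of Theorem \ref{thm2}. The second one deals with the constants, and ends with the second moment estimate needed for Theorem \ref{thm1}.

\tableofcontents

\section{Expected Betti numbers of random linear sections}

\subsection{Notations}\label{notations}

The integer $m\ge1$ is fixed and $k=n-m$. The constants $c,C$ may depend on $m$, but never on $n$ or on the dimension of an ambient space. We write $z\cdot z'$ for the standard bilinear form of $\C^p$, $|z|$ for the Hermitian norm, and $B^p(R)\subset\C^p$ for the open ball of radius $R$. A holomorphic map is \emph{real} if it sends real points to real points. By the Cauchy estimate on complex lines, a holomorphic map bounded by $M$ on $B^p(R)$ is $(M/\delta)$-Lipschitz on $B^p(R-\delta)$, whatever the dimensions are.

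We also use the following form of Bulinskaya's lemma \cite[Proposition 6.12]{AW}. If a smooth Gaussian map has a nondegenerate value at every point of an open set, then almost surely $0$ is a regular value on this set.

\medskip\noindent\emph{Bounded submanifolds.}
We give $\R P^N$ the metric of the unit sphere. Let $x\in V$, and let $\hat x$ be a unit vector representing it. In the affine chart $\hat x+\hat x^\perp$, the manifold $V$ is near $x$ the graph of a map $\phi=\sum_{p\ge2}\phi_p$ from $T_xV$ to the normal space, with $\phi_p$ homogeneous of degree $p$. We call $V$ \emph{$A$-bounded} if
$$|\phi_p(v)|\le A^{p-1}|v|^p\qquad\text{for all }x\in V,\ p\ge2,\ v\in T_xV\otimes\C .$$
Since $\II_V(v,v)=2\phi_2(v)$, we then have $\ka,\nu\le2A$.

Kostlan polynomials of degree $d$ are the Gaussian linear forms on the Veronese variety $\{\hat x^{\otimes d}\}$. The latter has volume $d^{n/2}\Vol(\R P^n)$ and
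\begin{equation}\label{veronese}
\phi_p(v)=\Big(\tbinom dp d^{-p}\Big)^{1/2}\,v^{\otimes p},
\end{equation}
so it is $1$-bounded. So are the Segre varieties, where $\phi(u,v)=u\otimes v$, and the Grassmannians, where $\phi_p$ is the list of $p\times p$ minors.

\medskip\noindent\emph{Local statistics.}
Let $\M$ be the class of complete $m$-dimensional submanifolds of Euclidean spaces. We include in $\M$ the quotients by $\pm1$ of the symmetric submanifolds of spheres of radius at least one. For $Z\in\M$, let $\dist$ be the intrinsic distance and $B(x,r)$ the intrinsic balls. Let $|\II|$ be the norm of the Euclidean second fundamental form, and set
$$\rho(x)=\inf_{y\in Z}\Big(\dist(x,y)+\frac1{1+|\II|(y)}\Big).$$
This function is $1$-Lipschitz, takes values in $(0,1]$, and $|\II|\le2/\rho(x)$ on $B(x,\rho(x)/2)$.

Let $(U,x,g)$ be a pointed Riemannian $m$-manifold whose closed ball of radius $R_0$ about $x$ is compact, and let $f$ be a continuous function on $U$. We say that pointed elements $(Z_l,x_l)$ of $\M$ \emph{$R_0$-converge} to $(U,x,g,f)$ if there are open embeddings $(U,x)\to(Z_l,x_l)$ under which the metrics and the functions $|\II|$ converge locally uniformly to $g$ and $f$. A \emph{local statistic} is a bounded function $J(Z,x)$ which, for some $R_0$, converges along every $R_0$-convergent sequence to a number depending only on the limit.

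\medskip\noindent\emph{Systems.}
Number the coordinates of $\C^n$ from $1-m$ to $k$, and identify $\C^{m+L}$ with $\{z_j=0\text{ for }j>L\}$. Let $\si_1\le\dots\le\si_k$ be $\sqrt n$ times the singular values of a standard Gaussian $k\times(n+1)$ matrix. Let $\gamma_1,\dots,\gamma_k$ be independent standard Gaussian vectors of some $\R^{N'}$, independent of $\si$. The dimension $N'$ may be enlarged at will.

A \emph{system of size $n$} is a pair of real holomorphic maps
$$\Phi:B^n(r_n)\to\C^{N'},\qquad \Xi:B^n(r_n)\to\C^n\times\C^{N''},$$
vanishing at $0$, possibly random but independent of $(\si,\gamma)$. We require that almost surely the equations
\begin{equation}\label{system}
\si_jz_j+\gamma_j\cdot\Phi(z)=0,\qquad 1\le j\le k,
\end{equation}
cut out transversally a submanifold of the real ball, which $\Xi$ embeds as an open subset of some $Z_n\in\M$. We take the origin as base point and write $J(Z_n)$, $\rho(Z_n)$. The \emph{model system} with parameters $\ka,\nu\ge0$ is given by $\Xi=\mathrm{id}$ and
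$$\Phi_{\ka,\nu}(z)=\Big(\frac{\ka}{\sqrt2}\,z\otimes z,\ \frac\nu2\,z\cdot z\Big).$$

A sequence of systems whose sizes and radii $r_n$ tend to infinity is \emph{admissible with limit $(\ka,\nu)$} if the following two conditions hold.
\begin{enumerate}
\item[(S1)] $|\Phi(z)|\le C|z|^2$, and for every $R$, $\sup_{B^n(R)}|\Xi(z)-z|$ is bounded by a deterministic sequence tending to $0$.
\item[(S2)] For every $L$, there is a map $\Phi^L$, independent of $(\si,\gamma)$ and obtained by composing $\Phi_{\ka,\nu}|_{\C^{m+L}}$ with a real linear isometry, such that $\sup_{B^{m+L}(R)}|\Phi-\Phi^L|\to0$ in probability for every $R$.
\end{enumerate}
We then denote by $Z_n^L\subset\R^{m+L}$ the intersection of the $L$ quadrics $\si_jz_j+\gamma_j\cdot\Phi^L(z)=0$, $j\le L$. It is almost surely transverse, by Bulinskaya's lemma away from the origin and because $\si_j>0$ at the origin. The same goes for the model system.

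\subsection{Statement of the results}

Theorem \ref{thm2} rests on a deterministic statement and a probabilistic one.

\begin{Proposition}\label{local}
Let $\beta$ be $b_i$ or $N_\Sigma$. For every $\ep>0$, there is a local statistic $J_\ep$ such that, for every closed $Z\in\M$,
$$\Big|\beta(Z)-\int_ZJ_\ep(Z,x)\,dx\Big|\le\ep\int_Z\rho^{-m-1/2}.$$
\end{Proposition}

\begin{Proposition}\label{limit}
Consider an admissible sequence with limit $(\ka,\nu)$, and let $J$ be a local statistic.
\begin{enumerate}
\item There is $C$ such that $\Pp(\rho(Z_n)<r)\le Cr^{m+1}$ for all large $n$ and all $r>0$.
\item $\displaystyle\lim_{L\to\infty}\limsup_{n\to\infty}\E\,|J(Z_n)-J(Z_n^L)|=0$.
\item $\E\,J(Z_n)$ converges to a number $\bar J(\ka,\nu)$, which depends only on $J$ and $(\ka,\nu)$ and is continuous in $(\ka,\nu)$. The same holds for $\E\,\rho(Z_n)^{-m-1/2}$, whose limit we denote by $\bar\rho(\ka,\nu)$.
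\end{enumerate}
\end{Proposition}

\subsection{Betti numbers and random nets}

\begin{proof}[Proof of Proposition \ref{local}]
On $B(x,\rho(x)/2)$, the Gauss equation bounds the sectional curvature by $C\rho(x)^{-2}$. Geodesics there have Euclidean curvature at most $2/\rho(x)$, so there is no short geodesic loop. Hence there is $a=a(m)\in(0,1/100)$ such that every ball $B(x,s)$ with $s\le20a\rho(x)$ is strongly convex and $2$-bi-Lipschitz to a Euclidean ball. Set $r=a\rho$ and $I=\int_Z\rho^{-m}$. Each ball $B(x,r(x)/8)$ contributes at least $c$ to $I$. Fix a continuous nonincreasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Suppose first that $\beta=N_\Sigma$. Let $Z_x$ be the component of $x$, and let $e(x)=\sup_{y\in Z_x}\dist(x,y)$. Set
\begin{equation}\label{Jsigma}
J(Z,x)=\chi\Big(\frac{e(x)}R\Big)\,\chi\Big(\frac1{R\rho(x)}\Big)\,\frac{\mathbf 1_{\{Z_x\cong\Sigma\}}}{\Vol(Z_x)} .
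\end{equation}
Since $\Vol(Z_x)\ge c\rho(x)^m$, this function is bounded, and it is a local statistic with $R_0=2R+2$. A component of diameter greater than $R$ contributes at least $cR$ to $I$. Therefore
$$0\le N_\Sigma(Z)-\int_ZJ\le \frac{CI}{R}+C\int_{\rho<1/R}\rho^{-m}\le CR^{-1/2}\int_Z\rho^{-m-1/2},$$
and it suffices to take $R$ large.

Suppose now that $\beta=b_i$. Call two points $p,p'$ \emph{separated} if $\dist(p,p')\ge\max(r(p),r(p'))$. As $r$ is $a$-Lipschitz, this holds as soon as $\dist(p,p')\ge r(p)/(1-a)$. Let $P$ be a set of pairwise separated points with marks $s_p\in[2,3]$. Then $\#P\le CI$, and the nerve $K(P)$ of the balls $B(p,s_pr(p))$ has degree at most $C$.

Take $T$ independent Poisson processes of intensity $r^{-m}dx$, with independent uniform marks. Let $P_0=\emptyset$. Obtain $P_t$ from $P_{t-1}$ by adding those points of the $t$-th process which are separated from its other points and from $P_{t-1}$. Call $x$ \emph{uncovered} at time $t$ if $\dist(x,P_t)\ge3r(x)/2$.

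Suppose that $x$ is uncovered at time $t-1$. With probability at least $c$, the $t$-th process has exactly one point in $B(x,2r(x))$, and this point lies in $B(x,r(x)/4)$. It is then added. So $x$ is uncovered at time $T$ with probability at most $(1-c)^T$.

Let $P'$ be a maximal set of pairwise separated points in $\{x:\dist(x,P_T)\ge7r(x)/4\}$, with marks equal to $2$. The balls $B(p,r(p)/8)$, $p\in P'$, are disjoint and uncovered, so $\E\#P'\le C(1-c)^TI$. The points of $P_T\cup P'$ are pairwise separated and their balls cover $Z$. By the nerve theorem, $K(P_T\cup P')$ is homotopy equivalent to $Z$. Hence
$$\E\,|b_i(Z)-b_i(K(P_T))|\le C(1-c)^TI .$$

We next use L\"uck's argument \cite{Lu}. The combinatorial Laplacian $\Delta$ on the $i$-chains of $K(P_T)$ is a positive semidefinite integer matrix. Its size is at most $CI$, its norm is at most some $D=D(m)\ge2$, and its kernel has dimension $b_i(K(P_T))$. The product of its nonzero eigenvalues is a positive integer, so at most $CI/\log(1/\eta)$ of them lie in $(0,\eta)$. Taking $\eta=l^{-1/2}$ gives, for every integer $l\ge2$,
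$$0\le\tr(1-\Delta/D)^l-b_i(K(P_T))\le CI/\log l .$$

Share each diagonal entry of $(1-\Delta/D)^l$ equally among the vertices of its simplex. The trace becomes $\sum_{p\in P_T}u(p)$, where $|u(p)|\le C$ and $u(p)$ depends only on the marked processes within a distance $C(T+l)$ of $p$. By the Mecke formula, its expectation is $\int_ZJ^0$. Here $J^0(Z,x)$ is $r(x)^{-m}$ times the sum over $t\le T$ of the expectation of $u(x)\mathbf 1_{\{x\in P_T\}}$, when $x$ is inserted in the $t$-th process with a uniform mark. In particular $|J^0|\le CT\rho^{-m}$.

The function $J=J^0\chi(1/(R\rho))$ is bounded. Let us check that it is a local statistic. Along an $R_0$-convergent sequence with $R_0$ large, the distances, the function $r$ and the volume densities converge uniformly on the relevant ball. The Poisson processes can thus be coupled so as to coincide there with probability tending to one. Finitely many inequalities decide which points are added and which balls meet, and in the limit they are almost surely strict. For the first kind, this is because the spheres about $p$ and the level sets of $\dist(p,\cdot)-r$ have measure zero. For the second kind, it is because the marks have a density.

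Choosing $T$ and $l$ large, and then $R$ large, ends the proof.
\end{proof}

\subsection{Incidence varieties and the hard edge}

Let $V$ be $A$-bounded, and write $\Lambda$ as the kernel of a standard Gaussian $k\times(N+1)$ matrix. For $x\in V$, split this matrix into three independent blocks: its value $F(x)$ on $\hat x$, its restriction $G$ to $T_xV$, and its restriction $\Gamma$ to the normal space. Let $\Pp_x$ be the law obtained by setting $F(x)=0$ and weighting by $\sqrt{\det GG^T}$, normalized to be a probability. By Bulinskaya's lemma, $Z=V\cap\Lambda$ is almost surely transverse under $\Pp$ and under $\Pp_x$.

As in \cite{SS,GW1}, the coarea formula on the variety of pairs $(\Lambda,x)$ with $x\in V\cap\Lambda$ gives, for every measurable $f\ge0$,
\begin{equation}\label{palm}
\E\int_Zf(\Lambda,x)\,dx=\frac{\Vol(\R P^m)}{\Vol(\R P^n)}\int_V\E_xf(\Lambda,x)\,dx .
\end{equation}
The constant depends only on $m$ and $n$, and is identified by taking $V=\R P^n$ and $f=1$.

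\begin{Lemma}\label{geometric}
Let $V_n$ be $A$-bounded of dimension $n\to\infty$, let $x_n\in V_n$, and let $\la=\la_n$ stay in a compact subset of $(0,\infty)$. Assume that $(\ka(x_n),\nu(x_n))/\la\to(\ka,\nu)$. Then, under $\Pp_{x_n}$, the sections $V_n\cap\Lambda$ dilated by $\la\sqrt n$ are given near $x_n$ by an admissible sequence of systems with limit $(\ka,\nu)$.
\end{Lemma}

\begin{proof}
The weight turns the Wishart density of $GG^T$ with $n$ degrees of freedom into the one with $n+1$. So the singular values of $G$ are the $\si_j/\sqrt n$. The law of $G$ is invariant under $O(n)$. We may thus choose a Haar distributed orthonormal basis $(e_a)$ of $T_xV$, independent of $\si$, and an orthonormal basis $(u_j)$ of $\R^k$, such that $Ge_a=0$ for $a\le0$ and $Ge_j=\si_ju_j/\sqrt n$ for $j\geq1$. The vectors $\gamma_j=\Gamma^Tu_j$ are standard Gaussian and independent of $\si$ and $(e_a)$.

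Put $y=z/(\la\sqrt n)$ in the basis $(e_a)$, and $\xi=\hat x+y+\phi(y)$. The equations of $\Lambda$ become (\ref{system}), with
$$\Phi(z)=\la n\,\phi(y),\qquad \Xi(z)=\la\sqrt n\,\Big(\frac{\xi}{\sqrt{\xi\cdot\xi}}-\hat x\Big).$$
These maps are defined for $|z|<c\sqrt n$, where $|\Phi(z)|\le C|z|^2$. On $B^n(R)$, we have $\Phi=\phi_2/\la+O(n^{-1/2})$ and $\Xi=\mathrm{id}+O(n^{-1/2})$. This gives (S1).

For (S2), consider $T_{abce}=\II_V(e_a,e_b)\cdot\II_V(e_c,e_e)$. By invariance,
$$\E\,T_{abce}=s\,\delta_{ab}\delta_{ce}+t\,(\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc}),\qquad |s|,|t|\le4A^2.$$
The two traces give $n^2\nu(x_n)^2=n^2s+2nt$ and $n^2\ka(x_n)^2=ns+(n^2+n)t$. Hence $(t,s)/\la^2\to(\ka^2,\nu^2)$. Each $T_{abce}$ is a $CA^2$-Lipschitz function of the basis, so its variance is $O(1/n)$ by the Poincar\'e inequality on $SO(n)$. For fixed $L$, the Gram matrix of the coefficients of $\phi_2/\la$ on $\C^{m+L}$ thus converges in probability to that of the coefficients of $\Phi_{\ka,\nu}$. Two finite families with close Gram matrices are close up to an isometry, which is (S2).
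\end{proof}

We need two facts about $\si$. The first one is due to J. A. Ram\'{\i}rez and B. Rider \cite[Theorem 1]{RR}: for every $L$, the vector $(\si_1,\dots,\si_L)$ converges in law, as $n\to\infty$, to a random vector of $(0,\infty)^L$. The second one is the following.

\begin{Lemma}\label{theta}
Let $\theta=\min_j\si_j/j$. Then $\E\,\theta^{-m-1}\le C$.
\end{Lemma}

\begin{proof}
The smallest singular value of a standard Gaussian $a\times b$ matrix, $a\le b$, is at most $s$ with probability at most $\big(e\sqrt b\,s/(b-a+1)\big)^{b-a+1}$. This estimate of Z. Chen and J. Dongarra \cite{CD} is Proposition A.3 of \cite{HMT}, the case $a=1$ being elementary. By interlacing, $\si_j/\sqrt n$ is at least the smallest singular value of the matrix obtained by deleting $j-1$ rows. Thus $\Pp(\si_j\le\ep j)\le(4\ep)^{m+j+1}$. Summing over $j$ gives $\Pp(\theta\le\ep)\le C\ep^{m+2}$ for $\ep\le1/8$.
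\end{proof}

\subsection{Elimination of the large singular values}

In the next statement, there are $p$ free variables, where $p=m$ or $m+1$. They are followed by $z_1,\dots,z_K$.

\begin{Proposition}\label{elim}
Let $0\le L\le K$, $R,M,\theta>0$ and $0<\eta\le1$. Let $\si_j\ge\theta j$ be given numbers, and let $\Psi:B^{p+K}(2R)\to\C^{N'}$ be a given real holomorphic map with $|\Psi|\le M$. Let $\gamma_j$, $L<j\le K$, be independent standard Gaussian vectors. Then, outside an event of probability at most
$$C\Big(\frac{M}{\eta\,\theta R\sqrt{L+1}}\Big)^{m+1},$$
where $C=C(m)$, there is a real holomorphic map $w:B^{p+L}(R)\to\C^{K-L}$ such that $|w|\le\eta R$ and
$$\si_jw_j(z)+\gamma_j\cdot\Psi(z,w(z))=0,\qquad L<j\le K .$$
Moreover, $w(z)=0$ at every point where $\Psi(z,0)=0$.
\end{Proposition}

\begin{proof}
Define $L=L_0<\dots<L_s=K$ by $L_t+1=\min(2^t(L+1),K+1)$. Set $\delta_t=2^{-t/8}R/100$, $R_0=R$ and $R_{t+1}=R_t+4\delta_t$, so that $R_s<2R$. By descending induction on $t$, we construct a real holomorphic map
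$$\psi_t:B^{p+L_t}(R_t)\to B^{p+K}(2R).$$
It preserves the first $p+L_t$ coordinates, solves the equations of index $j>L_t$, and depends only on the corresponding $\gamma_j$. We start with $\psi_s=\mathrm{id}$.

Assume that $\psi_{t+1}$ is constructed, and condition on the $\gamma_j$ with $j>L_{t+1}$. Set $f=\Psi\circ\psi_{t+1}$ and
$$g(z)=\big(\gamma_j\cdot f(z)\big)_{L_t<j\le L_{t+1}},\qquad S_t=\sup_{|z|<R_t+3\delta_t}|g(z)| .$$
Then $S_t$ is the supremum, over such $z$ and over unit vectors $u\in\C^{L_{t+1}-L_t}$, of the centered Gaussian process $\mathrm{Re}\,(u\cdot g(z))$. This process has variance at most $M^2$. Since $f$ is $(M/\delta_t)$-Lipschitz on this ball, its increments have variance at most
$$2M^2|u-u'|^2+2(M/\delta_t)^2|z-z'|^2 .$$
Both $u$ and $z$ have at most $C(L_t+1)$ coordinates. The Sudakov--Fernique inequality and Gaussian concentration give
$$\big(\E\,S_t^{m+1}\big)^{1/(m+1)}\le CM\,2^{t/8}\sqrt{L_t+1}.$$
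By Markov's inequality, we have
\begin{equation}\label{good}
S_t\le\eta\,\theta\,(L_t+1)\,\delta_t/2
\end{equation}
outside an event of conditional probability at most $C\big(2^{-t/4}M/(\eta\theta R\sqrt{L+1})\big)^{m+1}$. These probabilities add up to the stated bound.

Assume (\ref{good}). The map $\tilde g=(-g_j/\si_j)_j$ is bounded by $\eta\delta_t/2$ on the ball of radius $R_t+3\delta_t$. It is therefore $\frac12$-Lipschitz on the ball of radius $R_t+2\delta_t$. So for $z'\in B^{p+L_t}(R_t)$, the map $z''\mapsto\tilde g(z',z'')$ is a contraction of $\{|z''|\le\delta_t\}$. Its fixed point $w_t(z')$ is real holomorphic in $z'$ and bounded by $\eta\delta_t/2$. It vanishes if $f(z',0)=0$. We set $\psi_t(z')=\psi_{t+1}(z',w_t(z'))$.

Finally, write $\psi_0(z)=(z,w(z))$. Then $|w|\le\sum_t\eta\delta_t/2\le\eta R$. If $\Psi(z,0)=0$, descending induction gives $\psi_t(z,0)=(z,0)$ for every $t$, so $w(z)=0$.
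\end{proof}

We will apply Proposition \ref{elim} conditionally on $\si$ and on $\Psi$, and then integrate the probability of failure by means of Lemma \ref{theta}.

\subsection{Proof of Proposition \ref{limit}}

\begin{proof}[Proof of the first assertion]
Let $R\le1$. Apply Proposition \ref{elim} to $\Psi=\Phi$, with $p=m$, $L=0$, $K=k$, $\eta=1$ and $M=CR^2$. Outside an event of probability $CR^{m+1}$, we get a map $X(t)=\Xi(t,w(t))$ from the real ball of radius $R$ of $\R^m$ to $Z_n$, with $X(0)=0$. By (S1) and the Cauchy estimates, for large $n$ we have $|dX(v)|\ge|v|/2$ and $|d^2X|\le C/R$ on $\{|t|\le R/2\}$. The image of this ball therefore contains the intrinsic ball of radius $R/4$, and $|\II|\le C/R$ on it. Hence $\rho(Z_n)\ge cR$.
\end{proof}

\begin{proof}[Proof of the second assertion]
Assume that it fails. Then there are $\ep>0$ and, along a subsequence, integers $K=K_n\to\infty$ with
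\begin{equation}\label{absurd}
\E\,|J(Z_n)-J(Z_n^K)|\ge\ep .
\end{equation}
We may take $n$ as large as we wish in terms of $K$. So, by (S2), we may assume that $\Phi-\Phi^K\to0$ in probability, uniformly on balls of $\C^{m+K}$. Let $R_0$ be the range of $J$ and $R=R_0+1$.

\smallskip\noindent\emph{Step 1: elimination of the indices $j>K$.}
Apply Proposition \ref{elim} to $\Phi$, between the indices $K$ and $k$, with radius $8R$ and $\eta=K^{-1/4}$. With probability tending to one, we get a map $\psi(z)=(z,w(z))$ on $B^{m+K}(8R)$ which solves the equations of index $j>K$. By (S1) and the Cauchy estimates, there is a deterministic sequence $\ep_n\to0$ of positive numbers such that, still with probability tending to one,
$$|\Phi\circ\psi-\Phi^K|\le\ep_n\quad\text{and}\quad|\Xi\circ\psi-\mathrm{id}|\le\ep_n\qquad\text{on }B^{m+K}(8R).$$

\smallskip\noindent\emph{Step 2: simultaneous elimination of the indices $L<j\le K$.}
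Fix a large integer $L$. We add a free variable $\tau$ and set
$$\Psi(\tau,z)=\Phi^K(z)+\frac\tau{\ep_n}\big(\Phi(\psi(z))-\Phi^K(z)\big).$$
This map is bounded on $B^{1+m+K}(8R)$ independently of $n$. It vanishes for $z=0$ and does not depend on $\gamma_1,\dots,\gamma_K$. Apply Proposition \ref{elim} to it with $p=m+1$, radius $4R$ and $\eta=1/4$. Outside an event of probability $CL^{-(m+1)/2}$, we get a solution $v(\tau,z)$, with $v(\tau,0)=0$. Let $\Omega_n$ be the event that both steps succeed. It is independent of $\gamma_1,\dots,\gamma_L$.

On $B^{m+L}(3R)$, put $\zeta_\tau(z)=(z,v(\tau,z))$ and
$$X^0=\zeta_0,\quad f^0=\Phi^K\circ\zeta_0,\qquad X^1=\Xi\circ\psi\circ\zeta_{\ep_n},\quad f^1=\Phi\circ\psi\circ\zeta_{\ep_n}.$$
For $\iota=0,1$, let $F^\iota(z)=(\si_jz_j+\gamma_j\cdot f^\iota(z))_{j\le L}$. The real zero set of $F^0$ is embedded in $Z_n^K$ by $X^0$, and that of $F^1$ is embedded in $Z_n$ by $X^1$. Both embeddings fix the origin.

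The Cauchy estimate in $\tau$ gives $\zeta_{\ep_n}-\zeta_0=O(\ep_n)$. Hence $X^1-X^0$ and $f^1-f^0$ are $O(\ep_n)$. The dimension $m+L$ being now fixed, the mean value inequality shows that $F^1-F^0\to0$ in probability on $\Omega_n$, locally uniformly.

\smallskip\noindent\emph{Step 3: passage to the limit.}
Condition on $\Omega_n$, and let $\mathcal K^\iota(z,z')=X^\iota(z)\cdot X^\iota(z')$. These holomorphic kernels are uniformly bounded, and $\mathcal K^1-\mathcal K^0\to0$. Given $\si$ and $\mathcal K^0$, the components of $F^0$ are independent Gaussian functions, with means $\si_jz_j$ and covariance
$$\frac{\ka^2}2\,\mathcal K^0(z,z')^2+\frac{\nu^2}4\,\mathcal K^0(z,z)\,\mathcal K^0(z',z').$$
By Montel's theorem, $((\si_j)_{j\le L},\mathcal K^0,F^0)$ converges in law along a subsequence. The limit $(\si,\mathcal K,F)$ has the same conditional description, and $\mathcal K(z,z)\ge|z|^2$ for real $z$.

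Almost surely, $0$ is a regular value of $F$ on the real ball. At the origin, this is because $\si_j>0$. Elsewhere it follows from Bulinskaya's lemma, unless $\ka=\nu=0$, in which case $F$ is linear.

By Skorokhod's theorem, we may assume that $(\mathcal K^\iota,F^\iota)\to(\mathcal K,F)$ almost surely, for $\iota=0,1$. The metric of $X^\iota(\{F^\iota=0\})$ and the norm of its second fundamental form are continuous functions of the derivatives of $\mathcal K^\iota$ and $F^\iota$. Thus $Z_n^K$ and $Z_n$ both $R_0$-converge to the same limit, carried by $U=\{F=0\}\cap\{|z|<2R\}$. The closed ball of radius $R_0$ of $U$ is compact, since the limit metric dominates the Euclidean one.

So $J(Z_n)-J(Z_n^K)\to0$ in probability on $\Omega_n$. The left-hand side of (\ref{absurd}) is then at most $CL^{-(m+1)/2}+o(1)$ along the subsequence. For large $L$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of the third assertion]
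For fixed $L$, $J(Z_n^L)$ is a function of $(\si_1,\dots,\si_L)$ and of $L$ independent Gaussian quadratic forms, whose law depends only on $(\ka,\nu)$. This function is continuous at every transverse intersection. By \cite{RR}, $\E\,J(Z_n^L)$ converges to a number $a_L(\ka,\nu)$. By the second assertion, $\E\,J(Z_n)$ converges, and its limit is $\bar J(\ka,\nu)=\lim_La_L(\ka,\nu)$.

Let $(\ka_l,\nu_l)\to(\ka,\nu)$. Choose $n_l\ge l$ such that, for the model system of size $n_l$ and parameters $(\ka_l,\nu_l)$, the expectation of $J$ is within $1/l$ of $\bar J(\ka_l,\nu_l)$. These systems form an admissible sequence with limit $(\ka,\nu)$. Hence $\bar J(\ka_l,\nu_l)\to\bar J(\ka,\nu)$.

Finally, the functions $\min(\rho^{-m-1/2},T)$ are local statistics, and $\rho(Z_n)^{-m-1/2}$ is uniformly integrable by the first assertion. So the same conclusions hold for it.
\end{proof}

\subsection{Proof of the asymptotic formula of Theorem \ref{thm2}}

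We first need enough examples of bounded submanifolds.

\begin{Lemma}\label{criterion}
Assume that near each of its points $x$, $V$ is parametrized in the affine chart at $x$ by a real holomorphic map $P$ on $B^n(r)$, with $P(0)=\hat x$, $|P-\hat x|\le M$ and $|d_0P(v)|\ge\delta|v|$. Then $V$ is $A$-bounded for some $A=A(r,M,\delta)$.
\end{Lemma}

\begin{proof}
By the Cauchy estimates, $\|dP-d_0P\|\le\delta/2$ on a ball whose radius depends only on $(r,M,\delta)$. By the contraction principle, the component of $P$ along $T_xV$ has an inverse on a ball $B^n(r')$, with $r'=r'(r,M,\delta)$. So $|\phi|\le M$ on this ball, and $|\phi_p(v)|\le M(|v|/r')^p$ for every $p\geq2$.
\end{proof}

Call $(\ka,\nu)$ \emph{realizable} if, for some $A$, there are $A$-bounded manifolds $V_n$ of dimension $n\to\infty$ on which the two curvature functions are constant and converge to $\ka$ and $\nu$.

\begin{Lemma}\label{realizable}
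Every point of $[0,\infty)^2$ is a positive multiple of a realizable one.
\end{Lemma}

\begin{proof}
Linear subspaces realize $(0,0)$. By (\ref{veronese}), quadratic Veronese varieties realize $(1/\sqrt2,0)$. Let now $a,c\ge0$ and $b>0$, with $a^2+b^2+c^2=1$ and $(a,c)\neq(0,0)$. The map $X(x)=(a,bx,c\,x\otimes x)$ embeds the unit sphere $S^n$ in a projective space, and multiplies its metric by $s=b^2+2c^2$. Its image is $A$-bounded independently of $n$, by Lemma \ref{criterion} applied in the coordinates $y\mapsto(x+y)/\sqrt{1+y\cdot y}$, $y\perp x$.

On the unit tangent vector corresponding to a unit vector $v\perp x$, the second fundamental form takes the value
$$\Big(0,0,\frac{2c}s\,v\otimes v\Big)+X(x)-\frac1s\,(0,bx,2c\,x\otimes x).$$
So we realize $\ka^2=2c^2/s^2$ and $\nu^2=(b^2+4c^2)/s^2-1$. The latter is positive by the Cauchy--Schwarz inequality. The ratio $\ka/\nu$ is continuous in $(a,b,c)$, vanishes for $c=0$ and tends to infinity as $c\to1$. Hence it takes all values in $[0,\infty)$.
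\end{proof}

\begin{proof}[Proof of the asymptotic formula]
Set
$$\bar\beta(V)=\frac{\Vol(\R P^n)\ \E\,\beta(V\cap\Lambda)}{n^{m/2}\,\Vol(\R P^m)\,\Vol(V)},$$
and denote by $\langle\cdot\rangle_V$ the average over $V$. Fix $A$ and $\la>0$, and dilate $V\cap\Lambda$ by $\la\sqrt n$. By Lemma \ref{geometric}, Proposition \ref{limit} and the compactness of $[0,2A]^2$,
$$\E_xJ_\ep=\bar J_\ep\big(\ka(x)/\la,\nu(x)/\la\big)+o(1)$$
uniformly in $V$ and $x$, and likewise for $\rho^{-m-1/2}$. Proposition \ref{local} and (\ref{palm}) then give
\begin{equation}\label{main}
\Big|\bar\beta(V)-\la^m\big\langle\bar J_\ep(\ka/\la,\nu/\la)\big\rangle_V\Big|\le\ep\la^m\big\langle\bar\rho(\ka/\la,\nu/\la)\big\rangle_V+o(1).
\end{equation}

Apply (\ref{main}) to a sequence $V_n$ realizing $(\ka,\nu)$. As $\ep$ is arbitrary, $\bar\beta(V_n)$ has a limit $\ell\geq0$, and for all $\la$ and $\ep$,
$$\big|\la^{-m}\ell-\bar J_\ep(\ka/\la,\nu/\la)\big|\le\ep\,\bar\rho(\ka/\la,\nu/\la).$$
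By Lemma \ref{realizable}, there is therefore a function $\tilde c$ on $[0,\infty)^2$, homogeneous of degree $m$, such that
\begin{equation}\label{ctilde}
|\tilde c-\bar J_\ep|\le\ep\bar\rho\qquad\text{for every }\ep>0 .
\end{equation}
It is continuous, as a locally uniform limit of continuous functions. For an arbitrary $A$-bounded $V$, (\ref{main}) with $\la=1$ and (\ref{ctilde}) give
$$|\bar\beta(V)-\langle\tilde c(\ka,\nu)\rangle_V|\le C(A)\,\ep+o(1).$$
This is the formula of Theorem \ref{thm2}, with $c_\beta=\Vol(\R P^m)\,\tilde c$.
\end{proof}

\section{Universal constants and the law of large numbers}

\subsection{Positivity of the constants}

\begin{Lemma}\label{quadrics}
Let $\Sigma$ be a closed connected stably parallelizable $m$-manifold. There are quadratic forms $q_1,\dots,q_K$ on some $\R^{m+K}$ such that the component of the origin in $\{z_j+q_j(z)=0,\ j\le K\}$ is cut out transversally and is diffeomorphic to $\Sigma$.
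\end{Lemma}

\begin{proof}
Embed $\Sigma$ in a Euclidean space with trivial normal bundle. It is then the transverse zero set of a smooth map on a tubular neighbourhood. Following H. Seifert \cite{Se}, approximate this map in the $C^1$ topology by a polynomial one. Introduce successively a new variable $u$ for each monomial of degree at least two, with an equation $u=u'u''$ in terms of earlier variables. This replaces the zero set by a graph over it, preserves transversality, and leaves only equations of degree at most two. It remains to move a point of the component to the origin and to change coordinates linearly.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm2}]
We use the model systems with parameters $(\ka,\nu)$ and the statistics (\ref{Jsigma}). Components of a model system have trivial normal bundle in $\R^n$. So if $\Sigma$ is not stably parallelizable, then $\bar J_\ep=0$, and $c_{N_\Sigma}=0$ by (\ref{ctilde}).

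Assume that $\ka>0$ and that $\Sigma$ is stably parallelizable. Take $q_1,\dots,q_K$ as in Lemma \ref{quadrics}, set $q_j=0$ for $j>K$, and choose $R$ such that the component lies in $\{|z|<R/2\}$. By Proposition \ref{elim} and \cite{RR}, we can fix $L\ge K$ and $C$ such that, for large $n$, the following holds with probability at least $1/2$:
\begin{itemize}
\item $\si_1,\dots,\si_L\in[1/C,C]$;
\item the equations of index $j>L$ are solved by a map $\psi(z)=(z,w(z))$ on $B^{m+L}(2R)$, with $|w|\le2R$ and $w(0)=0$.
\end{itemize}
Condition on such values of $\si$ and $(\gamma_j)_{j>L}$.

The map $g=(\gamma_j\cdot\Phi_{\ka,\nu}\circ\psi)_{j\le L}$ is a centered Gaussian holomorphic map of bounded variance. With probability at least $1/2$, it is bounded by a constant on $B^{m+L}(3R/2)$. Let $\delta>0$. The maps satisfying this bound are covered by a bounded number of balls of radius $\delta$ for the supremum norm $\|\cdot\|$ on $B^{m+L}(R)$. By Anderson's inequality, $\Pp(\|g\|\le\delta)\ge c(\delta)>0$, uniformly in $n$.

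As $\ka>0$, we can write $\si_jq_j=\gamma_j^*\cdot\Phi_{\ka,\nu}$ with $|\gamma_j^*|\le C$. Moreover $q_j\circ\psi=q_j$. Translating $\gamma_j$ by $\gamma_j^*$ multiplies the probability of a symmetric event by at least $\exp(-\sum_j|\gamma_j^*|^2/2)$. Hence
$$\Pp\big(\|g-(\si_jq_j)_{j\le L}\|\le\delta\big)\ge c'(\delta)>0 .$$

On this event, for small $\delta$, the remaining equations $z_j+g_j/\si_j=0$ are $C^2$-close to $z_j+q_j=0$ near the component, and they hold at the origin. So the component of the origin in $Z_n$ is diffeomorphic to $\Sigma$. Its diameter, its volume and its second fundamental form are bounded independently of $n$. Thus $\bar J_\ep(\ka,\nu)$ stays bounded away from zero as $\ep\to0$, and $c_{N_\Sigma}(\ka,\nu)>0$.

Finally, $b_i\ge N_\Sigma$ when $\Sigma$ is the $m$-torus. So $c_{b_i}\ge c_{N_\Sigma}$ at the realizable points, hence everywhere by homogeneity.
\end{proof}

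\subsection{Sections of ample line bundles}

\begin{proof}[Proof of Corollary \ref{cor1}]
The manifold $Z$ is a random linear section of the image $V_d$ of $\R X$ under the Kodaira embedding given by a real orthonormal basis of $H^0(X,L^d)$. Near $x\in\R X$, take real holomorphic coordinates which are orthonormal at $x$, and dilate them by $\sqrt{\pi d}$. Let $P$ be the resulting parametrization of $V_d$ in the affine chart at $x$. If $\Pi_d$ is the Bergman kernel in a holomorphic frame, then
$$P(z)\cdot\overline{P(z')}=\frac{\Pi_d(z,z')\,\Pi_d(0,0)}{\Pi_d(z,0)\,\Pi_d(0,z')}\ \longrightarrow\ e^{z\cdot\overline{z'}}\qquad\text{as }d\to\infty,$$
locally uniformly in $(z,z')$ and uniformly in $x$. This is the scaling limit of P. Bleher, B. Shiffman and S. Zelditch \cite{BSZ}.

By Lemma \ref{criterion}, $V_d$ is $A$-bounded for large $d$, with an absolute constant $A$. The limit kernel is that of $z\mapsto(z^{\otimes p}/\sqrt{p!})_{p\ge0}$, so $\ka^2\to1+1/n$ and $\nu^2\to2/n$ uniformly on $V_d$. Finally, $\Vol(V_d)\sim(\pi d)^{n/2}\Vol_h(\R X)$ and $\Vol(\R P^n)=\pi^{n/2}\Vol_{FS}(\R P^n)$. The result follows from Theorem \ref{thm2} and the continuity of $c_{b_i}$ at $(1,0)$.
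\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Theorem 1.1.1 of \cite{GW3} states that
$$\limsup_{d\to\infty}\frac{\E\,b_i(Z)}{d^{n/2}}\le\binom{n-1}{m}\,e_\R(i,m-i)\,\frac{\Vol_h(\R X)}{\Vol_{FS}(\R P^{k})}.$$
Since $\Vol_{FS}(\R P^n)=\sqrt\pi/\Gamma(\frac{n+1}2)$, we have $\Vol_{FS}(\R P^n)/\Vol_{FS}(\R P^k)\sim(2/n)^{m/2}$. The upper bound follows from Corollary \ref{cor1}.

For even $m$, B\"urgisser \cite{Bu} proved that the mean Euler characteristic of a Kostlan complete intersection is
$$d^{k/2}\sum_{l=0}^{m/2}\binom{-k/2}{l}(d-1)^l .$$
The last term dominates as $n\to\infty$. It remains to compare it with Theorem \ref{thm2} for the Veronese variety.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Let $F=(F_1,\dots,F_k)$ be the Kostlan polynomials, and let $S$ be their zero set in the unit sphere $S^n$. For $x\in S^n$, set
$$G_x=\frac{d_xF|_{x^\perp}}{\sqrt d},\qquad H_x=\frac{d^2_xF|_{x^\perp}}{\sqrt{d(d-1)}},\qquad D_x=\frac{\sqrt{\det G_xG_x^T}}{\E\sqrt{\det G_xG_x^T}} .$$
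The numerator of $D_x$ is distributed as a product of independent variables $\chi_{m+1},\dots,\chi_n$. So $\E D_x^2\le C\sqrt n$ and $\E D_x^4\le n^C$.

Fix $L$. Let $\si^x=(\si_j)_{j\le L}$, $(e_a)_{a\le L}$ and $(u_j)_{j\le L}$ be attached to $G_x$ as in Lemma \ref{geometric}, and let $Q^x=(u_j\cdot H_x(e_a,e_b))_{j,a,b\le L}$. We apply that lemma to the Veronese variety with $\la=\sqrt{(d-1)/d}$. The metric of $Z$ is then $n(d-1)$ times the round one. By (\ref{veronese}), the quadratic part of $\Phi$ is exactly $\Phi_{1,0}$, and we take it as $\Phi^L$. The manifold $Z_n^L$ at $x$ has equations
$$\si_jz_j+\frac12\sum_{a,b}Q^x_{jab}z_az_b=0,\qquad j\le L .$$
For a local statistic $J$, write $J_x$ for its value on this manifold. Under $\Pp_x$, the pair $(\si^x,Q^x)$ has a limit law $\mu_L$, and $J_x$ is a $\mu_L$-almost everywhere continuous function of this pair.

\begin{Lemma}\label{variance}
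For every sequence $d=d(n)\ge2$, the variable $Y=\int_SJ_x\,dx\,/\,\E\Vol(S)$ converges in $L^2$ to $a_L=\int J\,d\mu_L$.
\end{Lemma}

\begin{proof}
By (\ref{palm}), $\E Y\to a_L$. By the two-point Kac--Rice formula, $\E Y^2$ is the average over $(x,y)\in S^n\times S^n$ of
\begin{equation}\label{pair}
(1-q^{2d})^{-k/2}\ \E'\big(D_xD_yJ_xJ_y\big),\qquad q=x\cdot y,
\end{equation}
where $\E'$ is the expectation conditional on $F(x)=F(y)=0$.

Let $W=x^\perp\cap y^\perp$, and let $t_x$ be a unit vector of $x^\perp\cap W^\perp$. Write $G_x=(G'_x,a_x)$, with $G'_x=G_x|_W$ and $a_x=G_xt_x$, and likewise at $y$. The parts of $F$ of different degrees in the variables of $W$ are independent.
\begin{itemize}
\item The part of degree $0$ determines $F(x)$, $F(y)$, $a_x$, $a_y$ and $H_x(t_x,t_x)$. It is the only one affected by the conditioning.
\item The part of degree $1$ determines $H_x(t_x,\cdot)|_W$ and the standard Gaussian matrices $G_x'$ and $G_y'$, whose corresponding entries have correlation $q^{d-1}$.
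\item The part of degree $2$ determines $H_x|_W$ and $H_y|_W$.
\end{itemize}
Under $\E'$, the entries of $a_x$ are independent centered Gaussians of variance
$$1-\frac{d\,q^{2d-2}(1-q^2)}{1-q^{2d}}\le1 .$$
Multiplying the column $a_x$ by $s>0$ multiplies $D_x$, and each singular value, by a factor between $1$ and $s$. In particular, the moment bounds on $D_x$ also hold under $\E'$.

The density of $q$ is at most $C\sqrt n\,(1-q^2)^{(n-2)/2}$. Its product with (\ref{pair}) is thus at most $Cn(1+q^2)^{-k/2}(1-q^2)^{(m-2)/2}$ in absolute value. So the range $|q|>n^{-0.45}$ is negligible. In the remaining range, the first factor of (\ref{pair}) tends to $1$. It therefore suffices to prove the following claim for every sequence with $|q|\le n^{-0.45}$: under the measure $D_xD_y\,d\Pp'$, the law of $(\si^x,Q^x,\si^y,Q^y)$ converges weakly to $\mu_L\otimes\mu_L$.

Given $a_x$ and $a_y$, consider an even function of $G'_x$ and an even function of $G'_y$. Their Hermite expansions have no term of degree one. So their covariance is at most $q^2$ times the product of their $L^2$-norms. Note that $q^2\,\E'D_x^2\to0$.

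\smallskip\noindent\emph{(a) The singular values.}
Let $f,f'$ be bounded and continuous on $(0,\infty)^L$. The function $D_xf(\si^x)$ is even in $G'_x$, and its expectation given $a_x$ depends only on $|a_x|$. Under both $\Pp$ and $\Pp'$, we have $|a_x|=(1+O(n^{-1/4}))\sqrt k$ outside an event of probability $\exp(-c\sqrt n)$. Such an event is negligible, by the bound on $\E D_x^4$. By the remark on rescaling $a_x$ and the tightness of $\si^x$ in $(0,\infty)^L$ under $\Pp_x$, the conditional expectation is $\E_xf(\si^x)+o(1)$, uniformly over these values of $|a_x|$. The covariance bound gives
$$\E'\big(D_xD_yf(\si^x)f'(\si^y)\big)=\E_xf(\si^x)\ \E_yf'(\si^y)+o(1).$$

\smallskip\noindent\emph{(b) The singular vectors.}
Write $e_a=e'_a+\alpha_at_x$ with $e_a'\in W$, and let $P_x=\sum_{a\le L}e'_a\otimes e'_a$. The matrix $D_xP_x$ is even in $G'_x$. By invariance under $O(W)$, its expectation given $a_x$ is a multiple of the identity of $W$, with trace at most $(m+L)\,\E(D_x\mid a_x)$. Applying the covariance bound to each entry, we get
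$$\E'\big(D_xD_y\tr(P_xP_y)\big)\le C_L\big(1/n+q^2\big)\sqrt n\ \longrightarrow\ 0 .$$

\smallskip\noindent\emph{(c) The direction $t_x$.}
For a standard Gaussian matrix, the span of the $e_a$ is uniformly distributed. So all $|\alpha_a|\le n^{-0.4}$ outside an event of probability $C_L\exp(-cn^{0.2})$. The same holds under $\Pp'$, since the law of $G_x$ then has density at most $\exp(Cn^{0.1})$ with respect to the standard one. Given $G_x$, the variables $u_j\cdot H_x(t_x,e'_a)$ are centered Gaussians of variance at most one. Also, $|H_x(t_x,t_x)|\le n^{0.6}$ outside an event of probability $\exp(-cn)$. So $Q^x$ differs from
$$\tilde Q^x=\big(u_j\cdot H_x(e'_a,e'_b)\big)_{j,a,b\le L}$$
by $O(n^{-0.2})$, outside an event whose probability decays faster than any power of $n$. This event is again negligible for $D_xD_y\,d\Pp'$. The same goes at $y$.

\smallskip
Now condition on the parts of $F$ of degrees $0$ and $1$. The arrays $\tilde Q^x$ and $\tilde Q^y$ are then jointly centered Gaussian. By (c), the covariance of each one tends to that of $Q^x$ under $\mu_L$. Their cross covariances are $O(\tr(P_xP_y))$, and tend to zero in measure by (b). Together with (a), this proves the claim. Hence $\E Y^2\to a_L^2$.
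\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\beta$ be $b_i$ or $N_\Sigma$. By (\ref{palm}), the dilated manifold $Z$ has mean volume
$$v_n=d^{k/2}\big(n(d-1)\big)^{m/2}\Vol(\R P^m).$$
Take $J=J_\ep$ in Lemma \ref{variance}. By Proposition \ref{local} and (\ref{palm}),
$$\E\,\Big|\frac{\beta(Z)}{v_n}-Y\Big|\le\ep\,\E\,\rho(Z_n)^{-m-1/2}+\E\,|J_\ep(Z_n)-J_\ep(Z_n^L)| .$$
Let $n\to\infty$, then $L\to\infty$, then $\ep\to0$. By Lemma \ref{variance}, Proposition \ref{limit} and (\ref{ctilde}), $\beta(Z)/v_n$ converges in $L^1$ to $\tilde c(1,0)$. This is Theorem \ref{thm1}, with limit $c_\beta(1,0)$. The statements on positivity are those of Theorem \ref{thm2}.
\end{proof}

It remains to justify the equivalent of $B$ used in the introduction. The Euler characteristic of a smooth complex intersection of $k$ hypersurfaces of degree $d$ in $\C P^n$ is
$$d^k\sum_{l=0}^m(-1)^l(m+1-l)\binom{k+l-1}{l}(d-1)^l .$$
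By the Lefschetz hyperplane theorem, its absolute value differs from $B$ by $O(m)$. The last term dominates as $n\to\infty$, uniformly in $d\ge2$.

\end{document}
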